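\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bd}{\partial_{\infty}}

\title{One-ended Borel Anosov groups in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract} We prove that, for every $q\geqslant 3$, the fundamental group of $q$ copies of a suitable compact surface glued along their boundary admits a Borel Anosov representation into $\SL(7,\R)$. Hence Sambarino's question has a negative answer even for one-ended groups, with counterexamples in infinitely many quasi-isometry classes. Seven is the smallest dimension in which the answer is negative. \end{abstract}
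\maketitle

\section{Introduction}
This paper concerns the following question of Andr\'es Sambarino (see \cite{CT,Ts}). We show that in dimension $7$ it has a negative answer, even for one-ended groups.
\medskip

\noindent\textbf{Sambarino's Question:} \emph{Must a torsion free word hyperbolic group with a Borel Anosov representation into $\SL(d,\R)$ be a free group or a closed surface group?}
\medskip

Anosov representations, defined by Labourie \cite{La} and Guichard--Wienhard \cite{GW}, play in higher rank the role that convex cocompact representations play in rank one. The Borel Anosov condition is the strongest of the Anosov conditions: it asks that every ratio of consecutive singular values grow exponentially in the word length. The examples in the literature, such as Hitchin representations \cite{La}, Barbot's representations \cite{Ba} and those of Yao--Zhang \cite{YZ}, are representations of virtually free groups and virtual surface groups.

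The answer is positive for $d=3,4$ by Canary--Tsouvalas \cite{CT}, for $d\equiv 2 \bmod 4$ by Tsouvalas \cite{Ts}, and for $d\neq 5$, $d\not\equiv 0,\pm1 \bmod 8$ by Dey \cite{De}. It is also positive for subgroups of $\mathsf{Sp}(2n,\R)$, by Dey--Greenberg--Riestenberg \cite{DGR}. When $d\equiv 0,\pm 1 \bmod 8$, Evans--Riestenberg \cite{ER} found higher dimensional spheres of pairwise transverse full flags, but these spheres do not come with Anosov groups.

For a compact surface $S$ with connected boundary, let $\Gamma_q(S)$ be the fundamental group of the complex obtained by gluing $q$ copies of $S$ along $\partial S$.

\begin{theorem}\label{main} For every $q\geqslant 3$ there is a compact orientable surface $S$, of positive genus and with connected boundary, such that $\Gamma_q(S)$ admits a Borel Anosov representation into $\SL(7,\R)$. The image lies in the split real group of type $G_2$. \end{theorem}

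\noindent The group $\Gamma_q(S)$ is torsion free, word hyperbolic and one-ended. It is not virtually a surface group, because two of the copies of $S$ carry a closed surface subgroup of infinite index. Its limit set is a connected set of pairwise transverse flags in which $q$ arcs branch from each point of a dense subset.

More generally, a \emph{surface amalgam} is a connected complex built from finitely many circles and compact orientable surfaces with boundary, of negative Euler characteristic, by gluing each boundary component homeomorphically to a circle, at least three to each circle.

\begin{corollary}\label{amalgams} The fundamental group of every surface amalgam is quasi-isometric to a Borel Anosov subgroup of $\SL(7,\R)$. In particular, the one-ended Borel Anosov subgroups of $\SL(7,\R)$ fall into infinitely many quasi-isometry classes. \end{corollary}

\begin{corollary}\label{seven} The smallest $d$ for which Sambarino's question has a negative answer is $d=7$. \end{corollary}

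\noindent Apart from the case $d=5$, the positive half of Corollary \ref{seven} is contained in \cite{CT,Ts,De}. We do not treat the dimensions $d\geqslant 8$. Our groups split over $\mathbb{Z}$, and we do not know whether a rigid group, or a group of cohomological dimension at least $3$, can be Borel Anosov in some $\SL(d,\R)$.

The proof starts from a Fuchsian group in a subregular copy of $\mathsf{PSL}(2,\R)$ in $G_2$. Such a group is $P_2$-Anosov, but its top eigenvalues are double. We bend it along a spiralling ideal triangulation, as in the work of Thurston and Bonahon \cite{Bo}. The first observation is that the bent group is controlled by a self-dual convex cone in $\R^7$, much as Hitchin representations are controlled by total positivity \cite{FG}. The second is that bending back and forth makes these cones look arbitrarily narrow from the boundary geodesic. This leaves room to rotate $q$ copies of the surface about that geodesic. The resulting ping-pong is in the spirit of the combination theorems of Maskit and Dey--Kapovich \cite{DK}. A final perturbation separates the top eigenvalues of the boundary curve. We control it by a coding argument modelled on those of Sullivan \cite{Su} and Weisman \cite{We}.

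\section{Background}
In this section we collect the facts about Anosov representations and convex cones that we need, and we fix coordinates for $G_2$. We write $\R_+=[0,\infty)$.

\subsection{Anosov representations.} Let $\sigma_1(g)\geqslant\dots\geqslant\sigma_d(g)$ be the singular values of $g\in\SL(d,\R)$. By \cite{KLP,BPS}, a representation $\rho$ of a word hyperbolic group $\Gamma$ is \emph{$P_k$-Anosov} if and only if there are $c,C>0$ such that
$$\frac{\sigma_{k+1}(\rho(g))}{\sigma_k(\rho(g))}\leqslant Ce^{-c|g|}\qquad\text{for all } g\in\Gamma.$$
It is \emph{Borel Anosov} if this holds for all $k\leqslant d/2$. These conditions pass to quasiconvex subgroups.

\begin{theorem}[\cite{La,GW,BPS}]\label{anosov} The $P_k$-Anosov representations of $\Gamma$ form an open set. Each of them has continuous, equivariant, dynamics preserving maps $\xi^k$ and $\xi^{d-k}$ from $\bd\Gamma$ to the Grassmannians, with $\xi^k(x)\oplus\xi^{d-k}(y)=\R^d$ for $x\neq y$. If $g_n^{-1}\to y\in\bd\Gamma$, then every limit of $\rho(g_n)/\|\rho(g_n)\|$ vanishes on $\xi^{d-k}(y)$. \end{theorem}

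We use the avalanche principle as a local-to-global criterion.

\begin{fact}[{\cite[Chapter 2]{DuK}}]\label{avalanche} For every $\varepsilon>0$ there is $M>0$ with the following property. If invertible matrices $A_1,\dots,A_n$ satisfy $\sigma_1(A_k)\geqslant M\sigma_2(A_k)$ and $\|A_kA_{k+1}\|\geqslant\varepsilon\|A_k\|\|A_{k+1}\|$ for all $k$, then $\sigma_1(A_1\cdots A_n)\geqslant 2^n\sigma_2(A_1\cdots A_n)$. \end{fact}

\subsection{Convex cones.} A \emph{proper cone} is a closed convex cone $\cC$ which has non-empty interior and contains no line. The Hilbert metric on the rays in its interior is
$$d_{\cC}(\xi,\xi')=\log\sup\frac{\varphi(\xi)\psi(\xi')}{\varphi(\xi')\psi(\xi)},$$
where $\varphi,\psi$ range over the non-zero linear forms which are non-negative on $\cC$.

\begin{fact}[Birkhoff \cite{Bi}]\label{birkhoff} If a proper cone $\cC'\subset\cC$ has $d_{\cC}$-diameter at most $D$, then $d_{\cC}\leqslant\tanh(D/4)\,d_{\cC'}$ on the interior of $\cC'$. In particular, if each cone in a decreasing sequence has diameter at most $D$ in the previous one, then their intersection is one ray, interior to all of them. \end{fact}

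\subsection{The group $G_2$.} Let $V=V_1\oplus V_0\oplus V_{-1}=\R^2\oplus\R^3\oplus\R^2$. We write its vectors as $\xi=(w,m,u)$, with $m=(m_+,m_0,m_-)$, and set
$$\langle\xi,\xi'\rangle=(m,m')-u\cdot w'-u'\cdot w,\qquad (m,m')=m_0m_0'+\tfrac12(m_+m_-'+m_-m_+').$$
Identify $m$ with the quadratic form $m_+x_1^2+2m_0x_1x_2-m_-x_2^2$ on $V_{-1}$, whose discriminant is $(m,m)$. Then $\SL(2,\R)$ acts isometrically on $V$: in the standard way on $u$, dually on $w$, and by change of variables on $m$. This action commutes with $a_r(w,m,u)=(rw,m,u/r)$ for $r>0$. For a linear map $T:\R^2\to\R^3$, define $T^*$ by $T^*m\cdot u=(m,Tu)$, and put
$$X_T(w,m,u)=(T^*m,Tu,0).$$

Let $\G\subset\SO(V)$ be the connected split group of type $G_2$. We use the standard description of its contact grading $\g=\g_{-2}\oplus\dots\oplus\g_2$ (see \cite[Lecture 22]{FH} for the weights). The subalgebra $\g_0\cong\mathfrak{gl}(2,\R)$ is generated by the two actions above. The subspace $\g_1$ consists of the $X_T$ with $Tu=F(u,\cdot,\cdot)$, where $F$ is a binary cubic viewed as a symmetric trilinear form. For a suitable Euclidean norm on $V$, every element of $\G$ has $\sigma_1=\sigma_2\sigma_3$ and $\sigma_4=1$. Thus $\sigma_3/\sigma_4=\sigma_1/\sigma_2$, and \emph{a representation into $\G$ which is $P_1$-Anosov and $P_2$-Anosov is Borel Anosov in $\SL(7,\R)$.}

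For $s\in\R$, define $z_s\in\SL(2,\R)\subset\G$ and $T_s:\R^2\to\R^3$ by
\begin{gather*}
z_s(w,m,u)=\big((e^sw_1,e^{-s}w_2),\ (e^{2s}m_+,m_0,e^{-2s}m_-),\ (e^{-s}u_1,e^su_2)\big),\\
T_se_1=(e^{3s},e^{s},e^{-s}),\qquad T_se_2=(e^{s},-e^{-s},e^{-3s}).
\end{gather*}
Put $X_s=X_{T_s}\in\g_1$ and $X=X_0$. Then $X_s=z_sXz_{-s}$ and $T_0^*T_0=2I$. Let $Y(w,m,u)=(0,T_0w,T_0^*m)$, so that $[X,Y]=\operatorname{diag}(2,0,-2)\in\g_0$.

The cubic of $X$ has distinct roots, so $\operatorname{ad}X:\g_0\to\g_1$ is bijective. By duality, so is $\operatorname{ad}X:\g_{-1}\to\g_0$. Since two members of an $\mathfrak{sl}_2$-triple determine the third, $Y\in\g_{-1}$. We obtain a homomorphism $\iota:\mathsf{PSL}(2,\R)\to\G$ whose image has trivial centralizer in $\g$. It sends the M\"obius maps $z+t$, $z/(tz+1)$, $rz$ and $-1/z$ to $e^{tX}$, $e^{tY}$, $a_r$ and $\varpi=e^Xe^{-Y}e^X$ respectively. Explicitly,
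\begin{align*}
e^X(w,m,u)&=(w+T_0^*m+u,\ m+T_0u,\ u),\\
e^Y(w,m,u)&=(w,\ m+T_0w,\ u+T_0^*m+w),\\
\varpi(w,m,u)&=(u,\ -(m_-,m_0,m_+),\ w).
\end{align*}
In particular $\varpi z_s\varpi=z_{-s}$.

\section{Proof of the main result}
We begin with the positivity on which the construction rests. For a cone $\cC\subset V$, let $\cC^\circ=\{\xi':\langle\xi,\xi'\rangle\leqslant0\text{ for all }\xi\in\cC\}$. From now on,
$$\cL=\{m: m_\pm\geqslant0,\ m_0^2\leqslant m_+m_-\},\qquad \cC=\R^2_+\times\cL\times\R^2_+.$$

\begin{lemma}\label{positivity}
\textup{(i)} The elements $e^X$, $e^Y$, $a_r$ and $z_s$ map $\cC$ into itself, and $\varpi\cC=\cC^\circ$.

\noindent\textup{(ii)} Let $M_k\in\{e^X,e^Y\}$ and $\alpha_k=a_{r_k}z_{\beta_k}$ with $\beta_k\neq0$. If the sequence $M_1,\dots,M_n$ contains four disjoint pairs of unequal consecutive terms, then $M_1\alpha_1\cdots M_n\alpha_n$ maps $\cC\smallsetminus\{0\}$ into the interior of $\cC$.

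\noindent\textup{(iii)} For large $N$, the proper cone $\cN=\{u\in\R^2_+,\ \|w\|+\|m\|\leqslant N(u_1+u_2)\}$ contains $e^Y\cC$ and $(e^X\varpi)^{\pm1}\cN^\circ$.
\end{lemma}

\begin{proof} The round cone $\cL$ is self-dual for $(\cdot,\cdot)$, and $T_0e_1$, $T_0e_2$ span two of its extreme rays. Hence $T_0\R^2_+\subset\cL$ and $T_0^*\cL\subset\R^2_+$, which gives (i).

For (ii), follow a non-zero vector of $\cC$ through the word. Note that $T_0^*m\neq0$ for non-zero $m\in\cL$, and that each property listed below persists once it holds. After one unequal pair, $m\neq0$. After a second, $u\neq0$ and $w\neq0$. After the next letter, $m$ is either interior to $\cL$ or a multiple of some $T_0e_i$. In the second case the next $\alpha_k$ moves it off both of these rays, and the following letter makes it interior. After a last unequal pair, all entries of $u$ and $w$ are positive.

For (iii), the $u$-component of $e^Y\xi$ is non-zero and lies in $\R^2_+$ for all non-zero $\xi\in\cC$. So $e^Y\cC\subset\cN$ for large $N$. A vector of $\cN^\circ$ has $w\in\R^2_+$ and $\|u\|+\|m\|\leqslant C\|w\|$, with $C$ independent of $N\geqslant1$. So $e^X\varpi\cN^\circ\subset\cN$ for large $N$. Taking polars gives the remaining inclusion. \end{proof}

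We fix $\cN$ and $q\geqslant3$. Define $b>0$ by $2\sinh^2b=\cos\frac1{16q}$. For $\mu,\nu\geqslant0$, not both zero, let $T=\mu T_b+\nu T_{-b}$. The diagonal entries and the off-diagonal entry of $T^*T$ are, respectively,
$$2\mu^2e^{\pm2b}+2\nu^2e^{\mp2b}+\mu\nu(2+2\cosh4b)\qquad\text{and}\qquad\mu\nu(\cosh6b-\cosh2b).$$
By Cauchy--Schwarz, the geometric mean of the diagonal entries is at least $\mu\nu(2+4\cosh2b+2\cosh4b)$, with equality when $\mu=\nu$. The off-diagonal entry is $2\sinh^2b$ times this quantity. Therefore
\begin{equation}\label{definite} T^*T\ \text{ is positive definite.}\end{equation}
Moreover, if $\overline T=\frac12(T_b+T_{-b})$, then the quadrant $\R^2_+$ has angle exactly $\frac1{16q}$ for the inner product $Q=\overline T^*\overline T$.

Let $R(\theta)\in\SL(2,\R)\subset\G$ be the rotation of $(V_{-1},Q)$ by $\theta$. Put $\theta_j=\frac j{4q}$ and $R_j=R(\theta_j)$ for $1\leqslant j\leqslant q$. Let $K^-\subset V_{-1}$ be the cone of vectors making a $Q$-angle at most $\frac12$ with $(1,1)$, and let $K^+=QK^-\subset V_1$. Then
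\begin{equation}\label{Kpm} u\cdot w>0\qquad\text{for all non-zero } u\in K^-,\ w\in K^+.\end{equation}

Given $\lambda\in(1,2)$, call $s:(0,\infty)\to\R$ \emph{alternating} if, for some $t_*>0$, it equals $(-1)^kb$ on $[t_*\lambda^k,t_*\lambda^{k+1})$ for all $k\in\mathbb{Z}$. Call a piecewise constant function \emph{admissible} if it differs from an alternating one by at most $\lambda-1$. For admissible $s$, let $c:\R_+\to\G$ solve
\begin{equation}\label{ode} c(0)=I,\qquad c'(t)=c(t)X_{s(t)}.\end{equation}
For $0<\tau\leqslant(\lambda-1)t$, put $\cN_j(t,\tau)=R_jc(t)z_{s(t)}a_\tau\cN$.

\begin{lemma}\label{crossing} There are $\lambda\in(1,2)$ and $C>1$ such that the following hold for every admissible $s$.

\noindent\textup{(i)} Every non-zero vector of $\cN_j(t,\tau)$ has $w$ in the interior of $K^+$ and $u$ in the interior of $K^-$.

\noindent\textup{(ii)} Suppose that $i\neq j$ or $t/t'\notin(\frac12,2)$. Then all non-zero $\xi\in\cN_i(t,\tau)$ and $\xi'\in\cN_j(t',\tau')$ satisfy
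$$C^{-1}\leqslant\frac{-\langle\xi,\xi'\rangle}{(t+t')^2\|u\|\|u'\|}\leqslant C.$$
In particular, $\cN_j(t',\tau')$ lies in $\cN_i(t,\tau)^\circ$ and has diameter at most $4\log C$ there.

\noindent\textup{(iii)} Suppose that $s$ is alternating. For $t,t'\geqslant0$ and $y,y'>0$, put $r=|t-t'|$ if $i=j$ and $r=t+t'$ otherwise. Then $\sigma_1$ and $\sigma_2$ of $(R_ic(t)a_y)^{-1}R_jc(t')a_{y'}$ are both within a factor $C$ of $(r^2+y^2+y'^2)/(yy')$.
\end{lemma}

\begin{proof} Replacing $s(t)$ by $s(\ell t)$ replaces $c(t)$ by $a_\ell^{-1}c(\ell t)a_\ell$. So we may assume that $t=1$ in (i) and that $t+t'=1$ in (ii).

As $\lambda\to1$, the integrals of $X_{s(\cdot)}-X_{\overline T}$ over subintervals of $[0,1]$ tend to $0$, uniformly in $s$. Hence $c(t)\to\exp(tX_{\overline T})$ uniformly on $[0,1]$. A vector of $\cN_j(t,\tau)$ with $t\leqslant1$ has the form $R_jc(t)(w,m,u)$, where $u\in\R^2_+$ and $\|w\|+\|m\|=O(\tau\|u\|)$. It therefore differs by $o(\|u\|)$ from
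$$\zeta_j(t,u)=R_j\exp(tX_{\overline T})(0,0,u)=\big(\tfrac{t^2}2QR_ju,\ t\,\overline TR(-2\theta_j)u,\ R_ju\big).$$
To see the middle entry, note that $Q$ is a multiple of the Hessian of the cubic of $\overline T$. A real cubic with definite Hessian is $\operatorname{Re}(\alpha x^3)$ in a complex coordinate $x$ for which the Hessian is a multiple of $|x|^2$. So $\overline Tu$ is the form $\operatorname{Re}(\alpha ux^2)$, and $R(\theta)\overline Tu=\overline TR(-2\theta)u$.

The cone $R_j\R^2_+$ lies within angle $\frac14+\frac1{16q}<\frac12$ of $(1,1)$. This proves (i) for $\lambda$ near $1$.

Let $\theta=\theta_j-\theta_i$, and let $\psi$ be the oriented $Q$-angle from $u$ to $u'$. Then
\begin{equation}\label{pairing}
-\langle\zeta_i(t,u),\zeta_j(t',u')\rangle=|u|_Q|u'|_Q\Big(\frac{t^2+t'^2}2\cos(\theta+\psi)-tt'\cos(2\theta-\psi)\Big).
\end{equation}
For $u,u'\in\R^2_+$ we have $|\psi|\leqslant\frac1{16q}$. If $i\neq j$, then $|\theta+\psi|\leqslant\frac54|\theta|<\frac74|\theta|\leqslant|2\theta-\psi|<1$, so the bracket has a positive lower bound. If $i=j$, the bracket is $\frac12(t-t')^2\cos\psi$. This proves (ii) for $\lambda$ near $1$.

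For (iii), put $h=c(t)^{-1}R(\theta)c(t')$. For $\ell>0$ with $\ell\geqslant r$, the element $h_\ell=a_\ell^{-1}ha_\ell$ lies in a fixed compact subset of $\G$. We claim that, if $r>0$, the block $V_{-1}\to V_1$ of $h_r$ has uniformly bounded inverse. Rescale so that $r=1$.

If $i=j$, the block $V_{-1}\to V_0$ of $h$ is $\pm T$, where $T=\mu T_b+\nu T_{-b}$ and $\mu+\nu=1$. Since $hV_{-1}$ is isotropic, the block $V_{-1}\to V_1$ has symmetric part $\frac12T^*T$, and (\ref{definite}) applies. If $i\neq j$, this block, viewed as a bilinear form, is close to (\ref{pairing}). In the complex coordinate, (\ref{pairing}) is $\operatorname{Re}(\chi\bar uu')$, where $\operatorname{Re}\chi\geqslant\frac14(\cos\theta-\cos2\theta)>0$. This proves the claim for $\lambda$ near $1$.

Now write the element in (iii) as $a_{\ell/y}h_\ell a_{y'/\ell}$ with $\ell=\max(r,y,y')$. If $\ell$ is $y$ or $y'$, one outer factor is trivial and the estimate is clear. If $\ell=r$, the outer factors multiply the block $V_{-1}\to V_1$ by $r^2/(yy')$ and every other block by at most that number. The estimate then follows from the claim. \end{proof}

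We fix such a $\lambda$ and construct the surface. Let $L>1$. Take a hyperbolic one-holed torus whose geodesic boundary is so short that distinct boundary lines of its universal cover are more than $2L+2$ apart. Let $\Sigma_0$ be a cover of large odd degree with connected boundary; it exists because a cycle of odd length is a commutator of permutations. Attach to $\partial\Sigma_0$ a crown with four spikes and a rotational symmetry of order four. The result $\Sigma$ is bounded by four complete geodesics. If the degree is large, then
\begin{equation}\label{sparse}\text{two boundary lines of $\widetilde\Sigma$ are asymptotic or more than $2L+2$ apart.}\end{equation}

Each boundary line has a \emph{midpoint}, equidistant from its two neighbours. Glue opposite boundary lines of $\Sigma$ in the pattern of a torus, shifting the midpoints by $\log\lambda$ with the same handedness for both pairs. The metric completion is a compact orientable hyperbolic surface $S$ with one geodesic boundary component $\gamma$. The two glued lines spiral towards $\gamma$. We call them, and their lifts, \emph{seams}. The seams cut $\widetilde S$ into copies of $\widetilde\Sigma$, which we call \emph{pieces}.

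By symmetry, the midpoints next to a spike bound a horocyclic arc whose length is the same for all spikes. So, for the appropriate handedness, we can place $\widetilde S$ in the part $\{\operatorname{Re}z\geqslant0\}$ of the upper half-plane in such a way that $\gamma(z)=\lambda^4z$ and the seams ending at $\gamma^+=\infty$ are the lines $\operatorname{Re}z=\lambda^k$, $k\in\mathbb{Z}$. These lines cover the two seams of $S$ alternately.

Let $\Gamma=\Gamma_q(S)$, and let $Z$ be the universal cover of the $q$ glued copies of $S$. It is a $\mathrm{CAT}(-1)$ space made of copies of $\widetilde S$, the \emph{pages}, glued in a tree-like pattern along lifts of $\gamma$, the \emph{axes}. The \emph{tip} of an axis is the endpoint which is a translate of $\gamma^+$. The \emph{star} of an axis is the union of the axis and the pieces having a spike at its tip.

\begin{lemma}\label{star} Every geodesic segment of length at most $L$ in $Z$ lies in a star. \end{lemma}

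\begin{proof} By (\ref{sparse}), consecutive seams crossed by the segment are asymptotic. Suppose that a seam $\ell$ shares one end with the previous seam and its other end with the next one. In each piece adjacent to $\ell$, the midpoint of $\ell$ is more than $L+1$ away from both neighbours. So the crossing point lies more than $1$ beyond the first midpoint in one direction, and more than $1$ beyond the second midpoint in the other. This is impossible, since $\log\lambda<1$.

Hence all the seams crossed in one page have a common endpoint. If the segment reaches an axis, these seams accumulate on the axis and the common endpoint is its tip. Distinct axes have distinct tips, so the lemma follows. \end{proof}

Cut $\Sigma$ into ideal triangles with vertices at its spikes. This gives a spiralling triangulation of $S$. Give its edges real weights $\beta$: the two seams get $2b$ and $-2b$, and the remaining edges get small weights with sum zero.

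We attach an element $B(\Delta)\in\G$ to each triangle $\Delta$ of $\widetilde S$ by the following rule. If $\Delta$ and $\Delta'$ share an edge $\ell$, and $k\in\mathsf{PSL}(2,\R)$ maps $\{\operatorname{Re}z>0\}$ onto the side of $\ell$ containing $\Delta'$, then
$$B(\Delta')=B(\Delta)\,\iota(k)z_{\beta(\ell)}\iota(k)^{-1}.$$
The rule does not depend on $k$, because $z_s$ commutes with $a_r$. It is symmetric in $\Delta$ and $\Delta'$, because $\varpi z_s\varpi=z_{-s}$. As the dual graph is a tree, the rule determines $B$ up to left multiplication, and $\rho_S(g)=B(g\Delta)\iota(g)B(\Delta)^{-1}$ defines a representation of $\pi_1(S)$ which does not depend on $\Delta$.

Let $\Delta_n=(t_n,t_{n+1},\infty)$, $n\in\mathbb{Z}$, be the triangles at $\infty$. Let $s$ be constant on each $[t_n,t_{n+1})$, jump at $t_n$ by the weight of the edge $(t_n,\infty)$, and equal $b$ just to the right of one fixed seam of weight $2b$. A period contains each edge twice, so $s(\lambda^4t)=s(t)$. The function $s$ is admissible, and it is alternating when the small weights vanish.

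The path $B(\Delta_n)e^{tX}z_{-s(t)}$, $t\in[t_n,t_{n+1})$, is continuous and satisfies the differential equation in (\ref{ode}). We normalize $B$ so that
\begin{equation}\label{frame} B(\Delta_n)e^{tX}=c(t)z_{s(t)}.\end{equation}
Since $c(\lambda^4t)=a_{\lambda^4}c(t)a_{\lambda^4}^{-1}$, we get $\rho_S(\gamma)=a_{\lambda^4}$. This element commutes with every $R_j$. So there is a representation $\rho_0:\Gamma\to\G$ which equals $R_j\rho_SR_j^{-1}$ on the $j$th copy of $\pi_1(S)$.

\begin{proposition}\label{P2} We can choose $L$ and the weights so that all weights are non-zero, $\rho_0$ is $P_2$-Anosov, and the image of $\rho_S$ has trivial centralizer in $\g$. \end{proposition}

\begin{proof} The last two conditions are open, and $\rho_0$ depends continuously on the weights. So it is enough to prove them when the small weights vanish. In that case $B$ is constant on each piece. Thus $\rho_S(\pi_1\Sigma)$ is Zariski dense in a conjugate of the image of $\iota$, and its centralizer in $\g$ is trivial.

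Choose a $\rho_0$-equivariant map $\Phi:Z\to\G$, not necessarily continuous, as follows. On the axis of $\gamma$, let $\Phi(\sqrt{-1}\,y)=a_y$. At any other point $x$ of the $j$th page along this axis, let $\Phi(x)=R_jB(\Delta)\iota(k)$, where $\Delta$ contains $x$ and $k(\sqrt{-1})=x$.

Let $x=t+\sqrt{-1}\,y$ lie in the star of the axis of $\gamma$. By (\ref{frame}), $\Phi(x)$ equals $R_jc(t)a_y$ times a bounded element. For two points of this star, $2\cosh d(x,x')=(r^2+y^2+y'^2)/(yy')$, in the notation of Lemma \ref{crossing}(iii). By that lemma and Lemma \ref{star}, whenever $d(x,x')\leqslant L$, the first two singular values of $\Phi(x)^{-1}\Phi(x')$ are comparable to $e^{d(x,x')}$. The third, $\sigma_1/\sigma_2$, is therefore bounded. The constants do not depend on $L$.

Cut a long geodesic from a base point $o$ to $go$ at points $x_k$ whose spacing is between $L/4$ and $L/2$. If $L$ is large, Fact \ref{avalanche} applies to $A_k=\wedge^2(\Phi(x_{k-1})^{-1}\Phi(x_k))$. Hence $\sigma_2(\rho_0(g))/\sigma_3(\rho_0(g))$ grows exponentially in $d(o,go)$. \end{proof}

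We fix such a $\rho_0$ and write $E=\xi^2$ for its limit map. Then $\xi^5=E^\perp$ and $E(\gamma^\pm)=V_{\pm1}$. Call a point of $\bd\Gamma$ \emph{peripheral} if it is an endpoint of an axis. Take the closure in $\bd\Gamma\times V$ of the $\Gamma$-orbit of $(\{\gamma^+\}\times K^+)\cup(\{\gamma^-\}\times K^-)$, and let $K(x)$ be its fibre over $x$. Each $K(x)$ is a non-zero closed cone in $E(x)$.

\begin{proposition}\label{cones}
\textup{(i)} We have $K(\gamma^\pm)=K^\pm$. If $x\neq\gamma^\pm$, every non-zero vector of $K(x)$ has $w$ in the interior of $K^+$ and $u$ in the interior of $K^-$.

\noindent\textup{(ii)} If $x$ is not peripheral, then $K(x)$ is a single ray.

\noindent\textup{(iii)} If $x\neq y$, then $\langle\xi,\xi'\rangle<0$ for all non-zero $\xi\in K(x)$ and $\xi'\in K(y)$.
\end{proposition}

\begin{proof} We first attach cones to the triangulation of $\widetilde S$. For a half-plane $\h=k\{\operatorname{Re}z>0\}$ bounded by an edge, put $\cC(\h)=B(\Delta)\iota(k)\cC$, where $\Delta$ is either triangle along that edge. By Lemma \ref{positivity}(i) this is well defined, and the opposite half-plane $\h^c$ has $\cC(\h^c)=\cC(\h)^\circ$. The maps $z+1$ and $z/(z+1)$ send $\{\operatorname{Re}z>0\}$ to the two half-planes beyond the triangle $(0,1,\infty)$. So the same lemma shows that $\h'\subset\h$ implies $\cC(\h')\subset\cC(\h)$.

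A \emph{corner} $\kappa$ at a vertex $p$ is a triangle $\Delta$ together with its vertex $p$. Put $\cN_\kappa=B(\Delta)\iota(k)\cN$, where $k$ maps $(0,1,\infty)$ to $\Delta$ and $\infty$ to $p$. If $\h_\kappa$ is the half-plane beyond the side opposite to $p$, then $\cC(\h_\kappa)\subset\cN_\kappa$ by Lemma \ref{positivity}(iii). Taking polars gives
\begin{equation}\label{polar}\cN_\kappa^\circ\subset\cC(\h_\kappa^c).\end{equation}
We claim that
\begin{equation}\label{link}\text{distinct vertices $p,p'$ have corners $\kappa$ at $p$ and $\kappa'$ at $p'$ with }\cN_{\kappa'}^\circ\subset\cN_\kappa.\end{equation}
If $p$ and $p'$ belong to one triangle, this is Lemma \ref{positivity}(iii), since $1-1/z$ rotates $(0,1,\infty)$. Otherwise take the first and last triangles met by the geodesic from $p$ to $p'$. Then $\h_{\kappa'}^c\subset\h_\kappa$, and (\ref{polar}) applies.

Transport these cones to all pages, using the $R_j$ and $\rho_0$. By (\ref{frame}), the corners at $\gamma^+$ in the $j$th page have the cones $\cN_j(t_n,t_{n+1}-t_n)$. So Lemma \ref{crossing} applies at the tip of every axis.

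Let $\Pi$ be a page along an axis $A$. Let $U(A,\Pi)\subset\bd\Gamma$ be the open set of endpoints of rays which leave $A$ through $\Pi$. We show that
\begin{equation}\label{location}K(x)\subset\bigcup\{\cN_\kappa:\kappa\text{ is a corner of $\Pi$ at the tip of $A$}\}\qquad\text{for }x\in U(A,\Pi).\end{equation}
First consider a translate of $K^\pm$ at an endpoint of another axis. Join $A$ to that axis by a chain of axes $A=A_0,\dots,A_n$ and pages, without backtracking. In the page between $A_{k-1}$ and $A_k$, choose corners $\kappa_{k-1}$ and $\kappa_k'$ at their tips as in (\ref{link}). By Lemma \ref{crossing}(i) and (\ref{Kpm}), the translate lies in $\cN_{\kappa_n'}^\circ$. By (\ref{link}) and Lemma \ref{crossing}(ii),
\begin{equation}\label{chain}\cN_{\kappa'_n}^\circ\subset\cN_{\kappa_{n-1}}\subset\cN_{\kappa'_{n-1}}^\circ\subset\dots\subset\cN_{\kappa_0}.\end{equation}
To pass to the closure, assume that $A$ is the axis of $\gamma$. The corners at $\gamma^+$ form finitely many $\langle\gamma\rangle$-orbits. By Lemma \ref{crossing}(i), taking the closure of the union of their cones only adds vectors of $K^+\cup K^-$. Since $E(x)$ meets $V_{\pm1}$ trivially for $x\neq\gamma^\pm$, this proves (\ref{location}). Together with Lemma \ref{crossing}(i), it also proves (i).

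To prove (ii) we consider two cases.

\emph{Case 1. A ray to $x$ passes through infinitely many pages.} Then the chain (\ref{chain}) is infinite. By (\ref{location}) and Lemma \ref{crossing}(ii), every $\cN_{\kappa_k'}^\circ$ contains $K(x)$, and each has bounded diameter in the previous one. Fact \ref{birkhoff} applies.

\emph{Case 2. The point $x$ is in the ideal boundary of a page $\Pi$.} A ray to $x$ in $\Pi$ crosses an infinite sequence of consecutive edges, and enters half-planes $\h_1\supset\h_2\supset\cdots$. A peripheral point $x'$ close to $x$ is an endpoint of, or lies beyond, a boundary axis of $\Pi$ whose tip is interior to the ideal boundary of $\h_k$. This tip has a corner $\kappa$ in $\Pi$ with $\h_\kappa^c\subset\h_k$. As above, $K(x')\subset\cN_\kappa^\circ$, and $\cN_\kappa^\circ\subset\cC(\h_k)$ by (\ref{polar}). Hence $K(x)\subset\cC(\h_k)$ for all $k$.

By construction, $\cC(\h_k)=F_k\cC$ with $F_{k+1}=F_kM_k\alpha_k$. Here $M_k\in\{e^X,e^Y\}$ records whether the ray turns left or right. The element $\alpha_k=a_{r_k}z_{\beta_k}$ records the shear and the weight of the next edge, so it belongs to a finite set and $\beta_k\neq0$.

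If the runs of equal letters $M_k$ have bounded length, then Lemma \ref{positivity}(ii) applies to all subwords of some fixed length $n$. There are finitely many such subwords, so $\cC(\h_{k+n})$ has bounded diameter in $\cC(\h_k)$.

Otherwise there are arbitrarily long maximal runs, all of them finite since $x$ is not peripheral. During a run the ray turns around one vertex. It enters the triangles at this vertex through the opposite side of a corner $\kappa'$, and leaves through the opposite side of a corner $\kappa$. So $\h_{\kappa'}^c$ and $\h_\kappa$ are among the $\h_k$. If the run is long enough, Lemma \ref{crossing}(ii) applies to $\kappa'$ and $\kappa$. With (\ref{polar}), it bounds the diameter of $\cC(\h_\kappa)$ in $\cC(\h_{\kappa'}^c)$.

In both situations Fact \ref{birkhoff} shows that $K(x)$ is a ray, interior to every $\cC(\h_k)$.

It remains to prove (iii). If $x$ or $y$ is peripheral, use (i) and (\ref{Kpm}). If an axis separates them, use (\ref{location}) and Lemma \ref{crossing}(ii). Otherwise the geodesic from $y$ to $x$ lies in one page and crosses an edge into some half-plane $\h$. By Case 2, $K(x)$ is interior to $\cC(\h)$ and $K(y)\subset\cC(\h)^\circ$. \end{proof}

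The representation $\rho_0$ is not $P_1$-Anosov, since $\rho_0(\gamma)=a_{\lambda^4}$ is not proximal. We now perturb it.

\medskip\noindent{\bf Theorem \ref{main}:} {\em For every $q\geqslant 3$ there is a compact orientable surface $S$, of positive genus and with connected boundary, such that $\Gamma_q(S)$ admits a Borel Anosov representation into $\SL(7,\R)$. The image lies in the split real group of type $G_2$.}

\begin{proof} Let $v\in\mathfrak{sl}(2,\R)\subset\g_0$ act on $V_{-1}$ as the $Q$-orthogonal reflection which negates $(1,1)$. For $t\geqslant0$, the element $e^{\pm tv}$ maps $K^\pm$ into itself and stretches its vectors by a factor comparable to $e^t$.

The curve $\gamma$ is a product of commutators of free generators of $\pi_1(S)$. Evaluation at $\gamma$ is a submersion $\operatorname{Hom}(\pi_1(S),\G)\to\G$ at every representation with trivial centralizer in $\g$ \cite{Go}. Applying this to each copy of $S$, we obtain representations $\rho_\eta:\Gamma\to\G$, for small $\eta>0$, such that
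$$\rho_\eta(\gamma)=a_{\lambda^4}e^{\eta v}\qquad\text{and}\qquad\lim_{\eta\to0}\rho_\eta=\rho_0.$$
They are $P_2$-Anosov for small $\eta$. It remains to show that they are $P_1$-Anosov.

\emph{Step 1. Thickened cones.} Fix a metric $d$ on $\Gamma\cup\bd\Gamma$ and a compact set $D\subset\bd\Gamma\smallsetminus\{\gamma^\pm\}$ whose $\langle\gamma\rangle$-translates cover $\bd\Gamma\smallsetminus\{\gamma^\pm\}$. Choose $r>0$ with $d(D,\gamma^\pm)\geqslant4r$ and $d(1,\bd\Gamma)>r$. By following geodesic rays and decreasing $r$, we may also assume that every $x\in\bd\Gamma$ is the limit of a sequence $g_n\in\Gamma$ with
\begin{equation}\label{conical}g_n^{-1}\to y,\qquad g_n^{-1}x\to x',\qquad d(x',y)\geqslant4r.\end{equation}

For $p\in\bd\Gamma$, let $O(p)$ be the closed $r$-ball about $p$ in $\Gamma\cup\bd\Gamma$. Let $W_\delta(p)$ be the closed convex cone generated by the $\delta$-balls about the unit vectors of all $K(x)$ with $x\in O(p)\cap\bd\Gamma$. By Proposition \ref{cones} and compactness, we can fix $\delta>0$ such that:
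\begin{itemize}
\item[(a)] $\langle\xi^*,\xi\rangle\leqslant-\delta\|\xi^*\|\|\xi\|$ whenever $\xi\in W_\delta(p)$, $\xi^*\in K(y)$ and $d(p,y)\geqslant2r$;
\item[(b)] if $p\in D$, every vector of $W_\delta(p)$ has $w\in K^+$ and $u\in K^-$.
\end{itemize}
By (a), the cones $W_\delta(p)$ are proper, and their Hilbert metrics dominate a fixed multiple of the angular metric. The unit vectors of $W_{\delta/2}(p)$ are uniformly interior to $W_\delta(p)$. So the two metrics are uniformly comparable on $W_{\delta/2}(p)$.

Say that $g\in\Gamma$ \emph{carries $p'$ into $p$} if
$$gO(p')\subset O(p)\qquad\text{and}\qquad\rho_\eta(g)W_\delta(p')\subset W_{\delta/2}(p).$$

\emph{Step 2. Non-peripheral points.} Let $x$ be non-peripheral and let $g_n\to x$ be as in (\ref{conical}). After passing to a subsequence, $\rho_0(g_n)/\|\rho_0(g_n)\|$ converges to some $\Theta\neq0$. For $x_1\neq y$ we have $g_nx_1\to x$, so $\Theta K(x_1)\subset K(x)$. If $x_1$ is peripheral, $K(x_1)$ spans $E(x_1)$, which is a complement to $E(y)^\perp\subset\ker\Theta$. As $K(x)$ is a ray, it follows that
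$$\Theta=-\langle\xi^*,\cdot\,\rangle\,\xi_x$$
for the unit vector $\xi_x\in K(x)$ and some $\xi^*\neq0$.

The adjoint of $\Theta$ is the limit of $\rho_0(g_n^{-1})/\|\rho_0(g_n)\|$, so it maps $K(x_2)$ into $K(y)$ for $x_2\neq x$. By Proposition \ref{cones}(iii), this forces $\xi^*\in K(y)$. By (a), the cones $\rho_0(g_n)W_\delta(p')$ with $d(p',y)\geqslant3r$ converge uniformly to the ray $K(x)$. The sets $g_nO(p')$ converge uniformly to $x$. Fix a large $n$. Then $g_n$ carries $g_n^{-1}p$ into $p$, for all $p$ near $x$ and all small $\eta$.

\emph{Step 3. Peripheral points.} Let $x=f\gamma^+$ with $f\in\Gamma$. The case $x=f\gamma^-$ is the same, with negative powers of $\gamma$. Let $p'\in D$ and $\xi\in W_\delta(p')$. By (b), and by (a) with $y=\gamma^-$, the component $w$ of $\xi$ lies in $K^+$ and has norm comparable to $\|\xi\|$.

For $n\geqslant0$, the $V_1$-component of $\rho_\eta(\gamma^n)\xi$ therefore lies in $K^+$ and has norm comparable to $\lambda^{4n}e^{\eta n}\|\xi\|$. The other components are $O(e^{2\eta n}\|\xi\|)$. So, if $e^\eta\leqslant\lambda$, the cone $\rho_\eta(\gamma^n)W_\delta(p')$ lies within angle $O(\lambda^{-3n})$ of $K^+$ and has angular diameter $O(e^{-2\eta n})$. The constants do not depend on $\eta$ or $p'$.

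Hence there is $n_0$ such that $f\gamma^n$ carries every $p'\in D$ into $p$, for all $n\geqslant n_0$, all $p$ near $x$ and all small $\eta$. Every $p\neq x$ close enough to $x$ has the form $f\gamma^np'$ with $p'\in D$ and $n\geqslant n_0$.

\emph{Step 4. The singular value gap.} Cover $\bd\Gamma$ by finitely many of the neighbourhoods from Steps 2 and 3, and fix $\eta>0$ small enough for all of them. From now on constants may depend on $\eta$.

Let $p_0$ be non-peripheral. Inductively, we find elements $f_k\gamma^{n_k}$, with $f_k$ in a fixed finite set and $n_k\in\mathbb{Z}$, which carry $p_k=(f_k\gamma^{n_k})^{-1}p_{k-1}$ into $p_{k-1}$. Here $n_k=0$ when Step 2 is used. Put $h_k=f_1\gamma^{n_1}\cdots f_k\gamma^{n_k}$.

The image of $W_\delta(p_k)$ in $W_\delta(p_{k-1})$ has Hilbert diameter $O(e^{-2\eta|n_k|})$. By Fact \ref{birkhoff}, the map $\rho_\eta(f_k\gamma^{n_k})$ contracts the Hilbert metrics by a factor $e^{-c(1+|n_k|)}$, for some $c>0$. So $\rho_\eta(h_k)$ maps a $\delta$-ball about a unit vector to a set of angular diameter $O(e^{-c\sum_{i\leqslant k}(1+|n_i|)})$. Such a ball contains two vectors whose images have wedge product of norm at least a constant times $\sigma_1\sigma_2$. Therefore
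\begin{equation}\label{gap}\frac{\sigma_2(\rho_\eta(h_k))}{\sigma_1(\rho_\eta(h_k))}\leqslant C_1e^{-c\sum_{i\leqslant k}(1+|n_i|)}\leqslant C_1e^{-c_1|h_k|}.\end{equation}
The same estimate holds for $h_{k-1}f_k\gamma^n$ when $n$ lies between $0$ and $n_k$. Indeed, Step 3 applies if $|n|\geqslant n_0$, and otherwise this element is a bounded distance from $h_{k-1}$.

These elements form a path in $\Gamma$ with bounded steps, which is unbounded by (\ref{gap}). Since $h_kO(p_k)\subset O(p_0)$ and $1\notin O(p_0)$, we have $d(h_k^{-1},p_k)>r$. This means that $h_k$ is a bounded distance from a geodesic ray from $1$ to $p_0$. The part of the path between $h_{k-1}$ and $h_k$ is a uniform quasigeodesic. So the whole path stays close to the ray, and thus passes close to each of its points.

Non-peripheral points are dense in $\bd\Gamma$, so every element of $\Gamma$ is a bounded distance from such a ray. Hence $\sigma_2/\sigma_1$ decays exponentially on $\rho_\eta(\Gamma)$. The representation $\rho_\eta$ is $P_1$-Anosov and $P_2$-Anosov and takes values in $\G$, so it is Borel Anosov. \end{proof}

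\noindent\emph{Proof of Corollary \ref{amalgams}.} By a theorem of Malone \cite{Ma} (see also \cite{CM}), the quasi-isometry type of the fundamental group of a surface amalgam depends only on the bipartite incidence graph of its surfaces and circles. After passing to a finite cover, we may assume that this graph has no multiple edges.

Let $q\geqslant3$ be the number of surfaces, and let $S$ be given by Theorem \ref{main}. If the $j$th surface has $n_j$ boundary components, replace it by a connected cyclic cover of degree $n_j$ of the $j$th copy of $S$. This cover has $n_j$ boundary components, each mapping homeomorphically to $\partial S$. The new amalgam has the same graph, and it maps to the $q$ glued copies of $S$ by a locally isometric embedding. So its fundamental group is a quasiconvex subgroup of $\Gamma_q(S)$, and is Borel Anosov.

Finally, $q$ is the largest number of components of the complement of two points in $\bd\Gamma_q(S)$, so it is a quasi-isometry invariant. \qed
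\medskip

\noindent\emph{Proof of Corollary \ref{seven}.} By Theorem \ref{main} we only need to consider $d\leqslant6$, and $d=2$ is classical. For $d\geqslant3$ we follow Dey's strategy \cite{De} of showing that a circle of transverse flags cannot be enlarged, using an argument which includes $d=5$.

Let $\Gamma$ be torsion free and Borel Anosov, and neither free nor a surface group. By \cite{BK} and \cite{Ga}, its boundary contains a circle $J$ and a point $y\notin J$. The limit flags over $J$ lie in the contractible set of flags transverse to the flag at $y$. So they have the form $g(x)F_0$, where $F_0$ is the standard flag and $g$ is a continuous map from $J$ to the universal cover of $\SL(d,\R)$.

For $x\neq x'$, the Bruhat decomposition writes $g(x)^{-1}g(x')$ uniquely as $n\omega an'$. Here $n,n'$ and $a$ lie in the connected lifts of the upper unipotent and positive diagonal groups, and $\omega\in\mathsf{Spin}(d)$ lies over an antidiagonal matrix with entries $\pm1$. The space of pairs of distinct points of $J$ is connected, so $\omega$ is constant. Exchanging $x$ and $x'$ gives $\omega^2=1$.

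The $(-1)$-eigenspace of an antidiagonal involution has dimension $\lfloor d/2\rfloor$ or $\lceil d/2\rceil$. An involution of $\SO(d)$ lifts to an involution of $\mathsf{Spin}(d)$ only if this dimension is divisible by $4$. Hence $d\equiv0,\pm1\bmod8$, and $d\geqslant7$. \qed

\section{Examples}
We end with two other ways of viewing the groups of Theorem \ref{main}.

\begin{example} Thickening the $q$ glued copies of $S$ gives a book of $I$-bundles. This is a compact $3$-manifold with incompressible boundary whose interior has a convex cocompact hyperbolic structure (see \cite{AC}). So there are freely indecomposable convex cocompact Kleinian groups, not virtually surface groups, which are isomorphic to Borel Anosov subgroups of $\SL(7,\R)$. \end{example}

\begin{example} Under the inclusions $\G\subset\SO(4,3)\subset\SO(4,4)$, every simple root of a larger group restricts to a simple root of $\G$. So $\rho_\eta$ is also Anosov with respect to a Borel subgroup in each of these three groups. In all of them the analogue of Sambarino's question fails for one-ended groups, in contrast with the symplectic groups \cite{DGR}. Our examples have cohomological dimension $2$; Li \cite{Li} showed that a Borel Anosov subgroup of $\G$ has virtual cohomological dimension at most $3$. \end{example}

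\end{document}
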